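\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\g}{\gamma}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Vax}{\mathcal{V}_{ax}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}

\title{Generic vorticity growth for three-dimensional\\
Euler flows in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study smooth, finite-energy solutions of the three-dimensional Euler
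equations in a half-space, with compactly supported vorticity and without any
symmetry. We prove that the vorticity is unbounded for an open and dense set of
initial data: either the solution blows up in finite time, or every Lebesgue
norm of its vorticity grows at least like $t^{1/2}$. This confirms, in this
setting, a conjecture of Yudovich. The set contains all axisymmetric, swirl-free
data of positive total circulation. Thus the stretching of colliding vortex
rings, studied by Choi--Jeong~\cite{CJ} and Gustafson--Miller--Tsai~\cite{GMT},
needs no pointwise sign condition and persists under non-axisymmetric
perturbations.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An ideal fluid above a flat wall is governed by the Euler equations
\begin{equation} \label{euler}
\begin{aligned}
  \p_t u + (u\cdot\nabla)u + \nabla p &= 0, \qquad \nabla\cdot u = 0
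     && \text{in } \HH, \\
  u\cdot e_z &= 0 && \text{on } \p\HH,
\end{aligned}
\end{equation}
with $u|_{t=0}=u^0$, where $\HH = \{x=(x',z) \;|\; x'\in\R^2,\ z>0\}$. The
vorticity $\om=\nabla\times u$ obeys
\begin{equation} \label{vort}
  \p_t\om = \nabla\times(u\times\om),
\end{equation}
and can be amplified by the flow. The subject of this paper is how common it is
for the amplification to continue without bound.

\subsection{Flows in a half-space}

We extend $u$ to $\R^3$ so that its horizontal components are even in $z$ and
its vertical component is odd, and call such fields \emph{mirror-symmetric}.
Fix an integer $s\geq4$. Let $\cX$ be the Banach space of divergence-free,
mirror-symmetric fields $u\in H^s(\R^3)$ whose vorticity is integrable and
tangent to the wall,
\begin{equation} \label{tangent}
  \om\cdot e_z=0 \quad\text{on } \p\HH,
\end{equation}
with the norm
\begin{equation} \label{norm}
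  \|u\|_{\cX} = \|u\|_{H^s(\R^3)} + \|\om\|_{L^1(\HH)} .
\end{equation}
We are mainly interested in the subspace
\[
  \cV = \{ u\in\cX \;|\; \om|_{\HH}\in C_c^\infty(\HH) \},
\]
with the same norm. Each divergence-free field in $C_c^\infty(\HH)$ is the
vorticity of exactly one $u\in\cV$, obtained by adding the image vorticity and
applying the Biot--Savart law. So $\cV$ describes all smooth, localized vortex
configurations in $\HH$, and the reflection places no restriction on them.

Finally, let $\Vax\subset\cV$ consist of the axisymmetric, swirl-free fields
$u=u_r(r,z)e_r+u_z(r,z)e_z$, where $(r,\theta,z)$ are cylindrical coordinates.
For these,
\[
  \om=-\zeta e_\theta, \qquad \zeta=\p_ru_z-\p_zu_r,
\]
and \eqref{vort} and incompressibility read
\begin{equation} \label{axi}
  \p_t\zeta+\p_r(u_r\zeta)+\p_z(u_z\zeta)=0, \qquad
  \p_ru_r+\frac{u_r}{r}+\p_zu_z=0 .
\end{equation}
The total circulation
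\[
  \Gamma=\int_0^\infty\!\!\int_0^\infty \zeta \,dr\,dz
\]
is conserved. With our sign convention, a vortex ring with $\zeta>0$ travels
toward the wall, that is, toward a head-on collision with its image.

\subsection{Smooth solutions}

The following facts are classical. See \cite{Kato,MB} for the local theory,
\cite{BKM} for the first item, and \cite{UY,SY,Danchin} for the second.

\begin{theorem} \label{exist}
For $u^0\in\cX$, the Euler equations on $\R^3$ have a unique maximal solution
$u\in C([0,T_{max});H^s)\cap C^1([0,T_{max});H^{s-1})$. It is mirror-symmetric,
hence solves \eqref{euler}, and its energy
\[
  E=\frac12\int_{\HH}|u|^2\,dx
\]
is constant. In addition:
\begin{itemize}
\item if $T_{max}<\infty$, then $\int_0^{T_{max}}\|\om(t)\|_\infty\,dt=\infty$;
\item if $u^0\in\Vax$, then the solution exists for all $t\in\R$, remains
axisymmetric and swirl-free, and satisfies
\begin{equation} \label{Kdef}
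  K:=\sup_{t}\|u_r(t)/r\|_\infty<\infty .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark} \label{preservation}
The flow map $X_t$ preserves volume, the half-space and the wall, and
$\om(X_t(x),t)=\nabla X_t(x)\,\om^0(x)$. It follows that $\cX$, $\cV$ and $\Vax$
are invariant. It also follows that $\|\om(t)\|_1$ is comparable to
$\|\om^0\|_1$ on compact subintervals of $[0,T_{max})$, and that the support of
$\om(t)$ has constant volume. For $u^0\in\cV$ this volume $V$ is finite, so
H\"older's inequality gives
\begin{equation} \label{holder}
  \|\om(t)\|_1\leq \max(1,V)\,\|\om(t)\|_q, \qquad 1\leq q\leq\infty .
\end{equation}
\end{remark}

\subsection{Growth of vorticity}

Yudovich \cite{Y1,Y2} conjectured that loss of smoothness is typical of ideal
flows: the vorticity in three dimensions, and its gradient in two, should be
unbounded for a substantial set of initial data. See \cite{MSY,DE} for
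discussions, and Alazard--Said \cite{AS} for a recent genericity theorem in two
dimensions.

In three dimensions, the known results on unbounded vorticity concern special
flows. Choi and Jeong \cite{CJ} proved growth for axisymmetric, swirl-free flows
with $\zeta\geq0$ in $\HH$. Their lower bound was improved by Gustafson, Miller
and Tsai \cite{GMT}, by Egamberganov and Yao \cite{EY}, and by Cao, Fan and Qin
(see \cite[Table~1]{dPJMW}). In the same class, del Pino, Juneman, Musso and Wei
\cite{dPJMW} constructed a vortex patch which attains the upper bound $t^{4/3}$
of \cite{LJ}. Infinite-time growth for certain axisymmetric flows with swirl is
proved in \cite{KPY}. Finite-time blow-up is known for axisymmetric flows of
limited smoothness \cite{Elgindi} or in a cylinder \cite{ChenHou}, and has
recently been announced for smooth data in $\R^3$ \cite{OpenAI,swirl}.

To our knowledge, none of these behaviours has been shown to survive general
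small perturbations, and no open set of smooth three-dimensional data with
unbounded vorticity was known. Continuous dependence on the data cannot supply
one, since it only applies on compact intervals of existence. Nor can one expect
the perturbed flow to stay near a symmetric one: in experiments, colliding rings
quickly lose their axisymmetry \cite{LN}.

\subsection{Results}

We say that a solution \emph{stretches} if $T_{max}=\infty$ and there is
$c=c(u^0)>0$ such that
\begin{equation} \label{growth}
  \|\om(t)\|_q\geq c\,(1+t)^{1/2}
  \qquad\text{for all } t\geq0,\quad 1\leq q\leq\infty .
\end{equation}
The main theorem assumes no symmetry, sign or smallness in $\HH$.

\begin{theorem} \label{main}
There is an open and dense set $\cG\subset\cV$ such that every solution with
$u^0\in\cG$ either blows up in finite time or stretches. In particular,
\[
  \sup_{0\leq t<T_{max}}\|\om(t)\|_\infty=\infty
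  \qquad\text{for all } u^0\in\cG .
\]
The same alternative, with only $q=1$ in \eqref{growth}, holds on an open and
dense subset of the Banach space $\cX$.
\end{theorem}

The second theorem identifies many elements of $\cG$. It concerns the class
$\Vax$, in which blow-up does not occur.

\begin{theorem} \label{axthm}
Let $u^0\in\Vax$, $u^0\neq0$, with $\zeta^0$ of arbitrary sign.
\begin{enumerate}
\item[(a)] If $\Gamma>0$, then $u^0\in\cG$, the solution stretches, and
\[
  \liminf_{t\to\infty}\,t^{-1/2}\|\om(t)\|_1\geq\frac{\pi}{64}\,\Gamma^{3/2}.
\]
\item[(b)] If $\Gamma=0$, then $\sup_{t\geq0}\|\om(t)\|_\infty=\infty$.
\item[(c)] For any $\Gamma$, we have $\sup_{t\in\R}\|\om(t)\|_\infty=\infty$.
\end{enumerate}
Moreover, the solution stretches for all data in a subset of $\Vax$ which is
open and dense for the norm $\|u\|_{H^s}+\|\om/r\|_1$.
\end{theorem}

\begin{remark}
Our starting point is the method of \cite{CJ,GMT}, which combines the
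monotonicity of the moments $\iint r^2\zeta$ and $\iint z\zeta$ with
conservation of energy. We truncate these moments at a length $L$. In the
evolution of the radial moment this costs only $O(EL^{-3})$, for any flow in
$\cX$, and we let $L$ grow so that the cost is integrable in time.

Other ingredients also have precedents. The derivatives of the two untruncated
moments were written in terms of the velocity by Egamberganov and Yao \cite{EY}.
The wall term in the first of their identities is familiar from the Kelvin
impulse of a bubble \cite{BC}, and Coutand \cite{Coutand} used such a term to
prove breakdown for a moving interface. A bound for $u_r/r$ with a weight in
$z$, akin to \eqref{Ndot} below, is due to Chae and Imanuvilov \cite{CI}.
\end{remark}

\begin{remark}
We do not claim that the exponent $1/2$ is optimal, and faster growth of
$\|\om\|_\infty$ is known for patches with $\zeta\geq0$. Some data must be
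excluded from Theorem~\ref{main}. If $u^0\in\Vax$ and $\zeta^0\leq0$, then
$\iint r^2|\zeta|$ is non-increasing, by \cite{CJ,GMT} and time reversal. Hence
$\|\om(t)\|_1=2\pi\iint r|\zeta|$ stays bounded for $t\geq0$.
\end{remark}

\begin{remark}
Outside $\Vax$ we do not decide between blow-up and stretching. Density in
Theorem~\ref{main} is obtained by adding one weak, distant vortex ring. So
\eqref{norm} may be replaced on $\cV$ by any stronger norm which is invariant
under horizontal translations, but we do not obtain density among data with a
prescribed support. The wall and condition \eqref{tangent} are essential to the
proof. We prove nothing for bounded domains, or for flows in $\R^3$ without a
plane of symmetry.
\end{remark}

\subsection{Organization}

Section~\ref{radial} introduces the truncated radial moment and shows that one
strict inequality, at one time, forces growth for the rest of the life of the
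solution. In Section~\ref{axisec} we use a truncated vertical moment to show
that swirl-free flows of positive circulation eventually satisfy this
inequality. Section~\ref{generic} treats openness and density. A standard
perturbation lemma is recalled in the appendix.

\subsection{Notation}

We write $\|\cdot\|_q$ for the norm of $L^q(\HH)$, and $\nabla'$ for the
gradient in $x'$. Vectors in $\R^2$ are identified with horizontal vectors in
$\R^3$. The symbol $\iint$ denotes integration over $\{r>0,\ z>0\}$ with respect
to $dr\,dz$. The letter $C$ stands for absolute constants, which may change from
line to line.

\section{The truncated radial moment and a criterion for growth}
\label{radial}

In this section $u$ is any solution with $u^0\in\cX$.

\subsection{The weight}

For $L>0$ and $z\geq0$, define two functions $P_L,\Theta_L$ and a horizontal
vector field $Y_L$ by
\begin{equation} \label{fourier}
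  (P_L,\Theta_L,Y_L)(x)=\frac1{(2\pi)^2}\int_{\R^2}
  \Big(1,\ \frac1{|\xi|},\ \frac{-i\xi}{|\xi|^2}\Big)\,
  e^{ix'\cdot\xi-z|\xi|-L^2|\xi|^2/4}\,d\xi .
\end{equation}
The integrals converge absolutely and are real. These functions and all their
derivatives are continuous on $\overline\HH$ and, by the Riemann--Lebesgue
lemma, tend to zero at infinity. Differentiating \eqref{fourier},
\begin{equation} \label{relations}
  \Delta\Theta_L=0,\qquad \nabla'\cdot Y_L=P_L=-\p_z\Theta_L,\qquad
  \p_zY_L=\nabla'\Theta_L .
\end{equation}
The function $P_L$ is the Poisson extension of the Gaussian
\[
  w_L(x')=\frac1{\pi L^2}e^{-|x'|^2/L^2},\qquad
  \int_{\R^2}w_L\,dx'=1,\qquad \int_{\R^2}|x'|^2w_L\,dx'=L^2 .
\]
Thus each $P_L(\cdot,z)$ is a radial probability density bounded by
$(\pi L^2)^{-1}$. As $Y_L$ is a radial field with divergence $P_L$,
\begin{equation} \label{Wdef}
  Y_L=\frac{W_L}{2\pi r}\,e_r,\qquad
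  0\leq W_L(r,z):=\int_{|y'|<r}P_L(y',z)\,dy'\leq\min\Big(1,\frac{r^2}{L^2}\Big).
\end{equation}
Note that $W_L(r,z)=W_1(r/L,z/L)$ and $W_1(r,0)=1-e^{-r^2}$. Set
$A_L=Y_L\times e_z$. By \eqref{relations} and \eqref{Wdef},
\begin{equation} \label{curlA}
  \nabla\times A_L=\nabla\Theta_L,\qquad |A_L|\leq\frac1{2\pi L}.
\end{equation}
For $v=(v',v_z)\in\R^3$ we have $|i\xi\cdot v'-|\xi|v_z|\leq|\xi||v|$, and so
\begin{equation} \label{hessian}
  |v\cdot(\nabla^2\Theta_L)v|\leq\frac{|v|^2}{(2\pi)^2}\int_{\R^2}|\xi|\,
  e^{-L^2|\xi|^2/4}\,d\xi=\frac{|v|^2}{\sqrt\pi\,L^3}\leq\frac{|v|^2}{L^3}.
\end{equation}

The \emph{truncated radial moment} is
\[
  R_L(t)=\int_{\HH}A_L\cdot\om(t)\,dx .
\]
By \eqref{curlA},
\begin{equation} \label{RL1}
  |R_L(t)|\leq\frac{\|\om(t)\|_1}{2\pi L}.
\end{equation}
For flows in $\Vax$ we have $R_L=\iint W_L\zeta$, and as $L\to\infty$ the
quantity $L^2R_L$ tends to the moment $\iint r^2\zeta$ of \cite{CJ,GMT}.

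\subsection{Approximate monotonicity}

\begin{lemma} \label{HJlem}
The function $(L,t)\mapsto R_L(t)$ is $C^1$ on $(0,\infty)\times[0,T_{max})$,
with
\begin{align}
  \p_tR_L&=B_L(u):=\frac12\int_{\p\HH}w_L|u|^2\,dx'
     +\int_{\HH}u\cdot(\nabla^2\Theta_L)u\,dx, \label{Rt}\\
  \p_LR_L&=-\frac1L\int_{\p\HH}w_L\,x'\cdot u\,dx' . \label{RL}
\end{align}
Consequently,
\begin{equation} \label{HJ}
  \p_tR_L\ \geq\ \frac12\int_{\p\HH}w_L|u|^2\,dx'-\frac{2E}{L^3}
  \ \geq\ \frac12(\p_LR_L)^2-\frac{2E}{L^3}.
\end{equation}
\end{lemma}

\begin{proof}
With $n=-e_z$ the outer normal, we use Green's formula
\begin{equation} \label{green}
  \int_{\HH}(\nabla\times F)\cdot A\,dx=\int_{\HH}F\cdot(\nabla\times A)\,dx
  +\int_{\p\HH}(n\times F)\cdot A\,dx' .
\end{equation}
First take $F=u\times\om$. On the wall, \eqref{tangent} gives
\[
  n\times F=(n\cdot\om)u-(n\cdot u)\om=0 .
\]
Test \eqref{vort} against $\chi(x/\varrho)A_L$, where $\chi$ is a cutoff
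function, integrate in time, and let $\varrho\to\infty$. Since $\om$ and $F$ are
in $L^1$, locally uniformly in time, and $A_L$ and $\nabla A_L$ are bounded, we
obtain from \eqref{curlA}
\[
  R_L(t_2)-R_L(t_1)=\int_{t_1}^{t_2}\!\!\int_{\HH}
  (u\times\om)\cdot\nabla\Theta_L\,dx\,dt .
\]
Now $u\times\om=\frac12\nabla|u|^2-\nabla\cdot(u\otimes u)$, with
$u\otimes u\in W^{1,1}$. Integrating by parts, and using $\Delta\Theta_L=0$
together with $\p_n\Theta_L=w_L$ and $u\cdot n=0$ on the wall, gives \eqref{Rt}.

Next, differentiating \eqref{fourier} in $L$ multiplies the integrand by
$-L|\xi|^2/2$. So $\p_LY_L$ and $\p_L\Theta_L$ are bounded, locally uniformly in
$L$, and by Plancherel's theorem they belong to $H^1(\HH)$. On the wall,
\[
  \p_LY_L=\frac L2\nabla'w_L=-\frac{x'}{L}\,w_L .
\]
Apply \eqref{green} with $F=u$ and $A=\p_LA_L$. The interior term is
$\int_\HH u\cdot\nabla\p_L\Theta_L\,dx=0$. The boundary integrand is
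$(u\times e_z)\cdot(\p_LY_L\times e_z)=u\cdot\p_LY_L$. This gives \eqref{RL}.

The right sides of \eqref{Rt} and \eqref{RL} are continuous in $(L,t)$, so $R_L$
is $C^1$. The first inequality in \eqref{HJ} follows from \eqref{hessian}, and
the second from \eqref{RL} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
Here is an interpretation, not needed in the proofs. For $u\in\cV$, the velocity
on the wall is the gradient of a potential $\phi$ which vanishes at infinity,
and $R_L=-\int w_L\phi\,dx'$. Bernoulli's law
$\p_t\phi+\frac12|\nabla'\phi|^2+p=0$ is a Hamilton--Jacobi equation, and
\eqref{hessian} says that the pressure is negligible on large scales. A
sufficiently deep and wide well in $\phi$ should therefore spread like $t^{1/2}$,
as in the Hopf--Lax formula, and the vortex lines around it must lengthen.
\end{remark}

\subsection{The growth criterion}

\begin{proposition} \label{criterion}
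Suppose that for some $L_0>0$ and $t_0\in[0,T_{max})$,
\begin{equation} \label{crit}
  \g:=R_{L_0}(t_0)-4\sqrt{E/L_0}>0 .
\end{equation}
Then
\begin{equation} \label{L1growth}
  \|\om(t)\|_1\geq\pi\g^{3/2}(t-t_0)^{1/2}\qquad\text{for } t_0\leq t<T_{max}.
\end{equation}
If $T_{max}=\infty$, then \eqref{growth} holds for $q=1$, and for all $q$ when
$u^0\in\cV$.
\end{proposition}

\begin{proof}
Fix $T>0$ with $t_0+T<T_{max}$, and let $L(t)$ solve
\[
  \dot L=\Big(\frac{4E}{L^3}+\frac\g T\Big)^{1/2},\qquad L(t_0)=L_0 .
\]
By \eqref{HJ}, and then $\dot L\geq2\sqrt E\,L^{-3/2}$,
\begin{align*}
  \frac d{dt}R_{L(t)}(t)
  &\geq\frac12(\p_LR_L)^2+\dot L\,\p_LR_L-\frac{2E}{L^3}
   \ \geq\ -\frac12\dot L^2-\frac{2E}{L^3}\\
  &=-\frac{4E}{L^3}-\frac\g{2T}
   \ \geq\ -\frac{2\sqrt E}{L^{3/2}}\,\dot L-\frac\g{2T}.
\end{align*}
Integrate over $[t_0,t_0+T]$. With $L_1=L(t_0+T)\geq\sqrt{\g T}$, we find
\[
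  R_{L_1}(t_0+T)\geq R_{L_0}(t_0)-4\sqrt{E/L_0}-\frac\g2=\frac\g2 .
\]
By \eqref{RL1}, $\|\om(t_0+T)\|_1\geq\pi\g L_1$, which proves \eqref{L1growth}.

If $T_{max}=\infty$, then $\|\om(t)\|_1$ also has a positive lower bound on
$[0,t_0+1]$, by Remark~\ref{preservation}. This gives \eqref{growth} for $q=1$.
For $u^0\in\cV$, the other exponents follow from \eqref{holder}.
\end{proof}

\section{Swirl-free flows without a sign condition}
\label{axisec}

Here we prove Theorem~\ref{axthm}, except for the assertion $u^0\in\cG$, which
is postponed to Section~\ref{mainproof}. We assume $u^0\in\Vax$ for the whole
section.

\subsection{A truncated vertical moment}

Let $\Phi(r,z)=e^{-r^2-z}$ and $\Phi_L(r,z)=\Phi(r/L,z/L)$, and define
\[
  Z_L(t)=\iint\Phi_L\,\zeta,\qquad N_L(t)=Z_L(t)+2R_L(t).
\]
At a fixed time, $Z_L=\Gamma-L^{-1}\iint z\zeta+O(L^{-2})$, so the decrease of
the vertical moment in \cite{CJ,GMT} corresponds to an increase of $Z_L$. In
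view of \eqref{RL1},
\begin{equation} \label{N0}
  \lim_{L\to\infty}N_L(0)=\Gamma .
\end{equation}
The growth of $N_L$ is measured by
\[
  D_L=L\iint\Phi_L\frac{u_r^2}{r}
  +\int_0^\infty re^{-r^2/L^2}u_r(r,0)^2\,dr
  +L\int_0^\infty e^{-z/L}u_z(0,z)^2\,dz .
\]

\begin{lemma} \label{Nlem}
There is an absolute constant $C_0$ such that, for $L\geq2$ and $K$ as in
\eqref{Kdef},
\begin{align}
  L^2\,\p_tN_L&\geq\frac12D_L-\frac{C_0E}{L}, \label{Ndot}\\
  |Z_L|&\leq C_0\sqrt{D_L\log L}+C_0\sqrt{E/L}+KL^{-2}. \label{Zbound}
\end{align}
\end{lemma}

\begin{proof}
The rescaled solution $Lu(Lx,L^2t)$ has energy $E/L$, and its quantities
$R_1,Z_1,D_1$ at time $t$ are the quantities $R_L,Z_L,D_L$ of $u$ at time
$L^2t$. In this proof we write $u$ for the rescaled solution, so that
\[
  \pi\iint r|u|^2=\frac EL,\qquad |u_r|\leq KL^2r .
\]
By the second equation in \eqref{axi},
\begin{align*}
  u_r\zeta&=\p_r(u_ru_z)+\tfrac12\p_z(u_z^2-u_r^2)+\frac{u_ru_z}{r},\\
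  u_z\zeta&=\tfrac12\p_r(u_z^2-u_r^2)-\p_z(u_ru_z)-\frac{u_r^2}{r}.
\end{align*}
By the first, $\dot Z_1=\iint(u_r\Phi_r+u_z\Phi_z)\zeta$, where the subscripts
$r,z$ on $\Phi$ denote derivatives. Substitute and integrate by parts, recalling
that $u_r=0$ on the axis and $u_z=0$ on the wall. This gives
\[
  \dot Z_1=\iint Q-\int_0^\infty re^{-r^2}u_r(r,0)^2\,dr
  +\frac12\int_0^\infty e^{-z}u_z(0,z)^2\,dz,
\]
where
\begin{align*}
  Q&=\Big(\Phi_{rz}-\frac{\Phi_z}{r}\Big)u_r^2
   +\Big(\Phi_{zz}-\Phi_{rr}+\frac{\Phi_r}{r}\Big)u_ru_z-\Phi_{rz}u_z^2\\
  &=\Phi\Big[\Big(2r+\frac1r\Big)u_r^2+(1-4r^2)u_ru_z-2ru_z^2\Big].
\end{align*}
Young's inequality yields
\[
  Q\geq\Phi\frac{u_r^2}{2r}-\Phi\Big(2+\frac{(1-4r^2)^2}{2}\Big)ru_z^2
  \geq\Phi\frac{u_r^2}{2r}-Cru_z^2 .
\]
On the other hand, the first inequality in \eqref{HJ} reads
\[
  \dot R_1\geq\int_0^\infty re^{-r^2}u_r(r,0)^2\,dr-\frac{2E}{L}.
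\]
Hence $\dot Z_1+2\dot R_1\geq\frac12D_1-CE/L$, which is \eqref{Ndot}.

For \eqref{Zbound}, integrate by parts in the definition of $Z_1$:
\[
  Z_1=-\iint\Phi u_r+2\iint r\Phi u_z-\int_0^\infty e^{-z}u_z(0,z)\,dz
  +\int_0^\infty e^{-r^2}u_r(r,0)\,dr .
\]
By the Cauchy--Schwarz inequality, the first and third terms are bounded by
$C\sqrt{D_1}$, and the second by $C\sqrt{E/L}$. Splitting the last integral at
$r=L^{-2}$, we bound it by
\[
  \int_0^{L^{-2}}KL^2r\,dr
  +\sqrt{D_1}\Big(\int_{L^{-2}}^\infty\frac{e^{-r^2}}{r}\,dr\Big)^{1/2}
  \leq KL^{-2}+C\sqrt{D_1\log L}. \qedhere
\]
\end{proof}

\subsection{From the vertical moment to the radial moment}

\begin{proposition} \label{transfer}
For each $\beta>0$ there is $L_*=L_*(\beta,E,K)$ with the following property.
If $L\geq L_*$ and $N_L(t_1)\geq\beta$ for some $t_1\geq0$, then
$R_L(t)>\beta/8$ for some $t\geq t_1$.
\end{proposition}

\begin{proof}
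Choose $L_*\geq2$ so that, for $L\geq L_*$,
\[
  C_0\sqrt{E/L}+KL^{-2}\leq\frac\beta4,\qquad
  \frac{C_0E}{L}\leq\frac{\beta^2}{16C_0^2\log L}.
\]
Suppose that $R_L\leq\beta/8$ on $[t_1,\infty)$, so that $Z_L\geq N_L-\beta/4$
there. At any time $t\geq t_1$ at which $N_L\geq\beta$, \eqref{Zbound} gives
\[
  \frac12N_L\leq N_L-\frac\beta2\leq Z_L-\frac\beta4\leq C_0\sqrt{D_L\log L},
\]
and then \eqref{Ndot} gives
\[
  L^2\,\p_tN_L\geq\frac{N_L^2}{8C_0^2\log L}-\frac{C_0E}{L}
  \geq\frac{N_L^2}{16C_0^2\log L}.
\]
Thus $N_L$ never falls below $\beta$ after $t_1$, and it becomes infinite in
finite time. This is impossible, since the solution is global.
\end{proof}

If $\Gamma>0$, then by \eqref{N0} the proposition applies with $t_1=0$ and
$\beta=\Gamma/2$. We conclude:
\begin{equation} \label{arrive}
  \text{for every sufficiently large $L$ there is $t_L\geq0$ with }\
  R_L(t_L)>\frac{\Gamma}{16}.
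\end{equation}

\subsection{Lower bounds and the proof of Theorem~\ref{axthm}}

\subsubsection{Positive circulation} \label{positive}

Let $\Gamma>0$. By \eqref{arrive}, condition \eqref{crit} holds for all large
$L_0$, with $\g\geq\Gamma/16-4\sqrt{E/L_0}$. By Proposition~\ref{criterion} the
solution stretches, and
\[
  \liminf_{t\to\infty}t^{-1/2}\|\om(t)\|_1
  \geq\pi\Big(\frac\Gamma{16}-4\sqrt{E/L_0}\Big)^{3/2}.
\]
Letting $L_0\to\infty$ gives the bound in (a).

\subsubsection{Zero circulation}

Let $\Gamma=0$ and $u^0\neq0$, and suppose for contradiction that
$\|\om(t)\|_\infty$ is bounded for $t\geq0$. The positive constants $b_j$ below
depend on the solution, but not on $t$ or $L$.

Since its support has fixed volume, $\om(t)$ is bounded in every $L^q$. By the
Biot--Savart law, $u(t)$ is then bounded in $L^{7/4}\cap C^{1/2}(\R^3)$. From
$0<2E\leq\|u\|_{7/4}^{7/4}\|u\|_\infty^{1/4}$ we get $\|u(t)\|_\infty\geq b_1$.
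The function $|u|$ tends to zero at infinity and is subharmonic in $\R^3$ away
from the support of the vorticity. So it attains its maximum on that support, at
a point with coordinates $(r(t),z(t))$, $z(t)>0$. The support moves with bounded
speed, whence
\begin{equation} \label{height}
  z(t)\leq b_2(1+t).
\end{equation}
By H\"older continuity and axisymmetry, $|u|\geq b_1/2$ within a fixed distance
of the circle $\{r=r(t),\,z=z(t)\}$. Conservation of energy therefore shows that
$r(t)$ is bounded.

We claim that there are $\varrho,b_3>0$ such that
\begin{equation} \label{urlower}
  \int_{|x-z(t)e_z|<\varrho}u_r(x,t)^2\,dx\geq b_3\qquad\text{for all }t\geq0 .
\end{equation}
Otherwise there are times $t_j$ at which this integral, with $\varrho=j$, is less
than $1/j$. A subsequence of $u(\cdot+z(t_j)e_z,t_j)$ converges locally
uniformly to a divergence-free field $v\in L^2(\R^3)$, and $v\neq0$ because
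$r(t_j)$ is bounded. But the horizontal part of $v$ vanishes, so $\p_zv_z=0$,
and $v\in L^2$ forces $v=0$. This proves the claim.

By mirror symmetry, at least half of the integral \eqref{urlower} comes from
$z>0$. If $L\geq2$ and $0\leq t\leq L$, then on that part of the ball
$1/r\geq r/\varrho^2$, and $\Phi_L\geq b_4$ by \eqref{height}. It follows that
$D_L(t)\geq b_5L$ for $0\leq t\leq L$. Integrating \eqref{Ndot} and using
\eqref{N0},
\[
  N_L(L)\geq N_L(0)+\frac{b_5}{2}-\frac{C_0E}{L^2}\geq\frac{b_5}{4}
\]
for large $L$. Proposition~\ref{transfer} provides a time at which
$R_L>b_5/32$, and this exceeds $4\sqrt{E/L}$ if $L$ is large. By
Proposition~\ref{criterion} the solution stretches, a contradiction. This
proves~(b).

The time reversal $u(t)\mapsto-u(-t)$ changes the sign of $\Gamma$, so (c)
follows from (a) and (b).

\subsubsection{Generic swirl-free data}

Consider the set of $u^0\in\Vax$ which satisfy \eqref{crit} with $t_0=0$ and
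some $L_0$. By Proposition~\ref{criterion}, the corresponding solutions stretch.
The set is open for the norm $\|u\|_{H^s}+\|\om/r\|_1$, because $R_L$ is linear
in $u$ and $|R_L|\leq\iint|\zeta|=\frac1{2\pi}\|\om/r\|_1$ by \eqref{Wdef}.

To see that it is dense, take any $u^0\in\Vax$, with energy $E$. Fix
$0\leq g\in C_c^\infty((1,2))$ with $\int g=1$, and set
\[
  G(z)=\int_{|z|}^\infty g,\qquad \Lambda=8\sqrt E+2,\qquad
  v_L=\Lambda L^{-3/2}\,\mathbb P\big[g(r/L)G(z)e_r\big],
\]
where $\mathbb P$ is the Leray projection on $\R^3$. Then $v_L\in\Vax$, with
scalar vorticity $\Lambda L^{-3/2}g(r/L)g(z)$ in $\HH$. Since $\mathbb P$ is
bounded on $H^s$,
\[
  \|v_L\|_{H^s}+\|(\nabla\times v_L)/r\|_1=O(L^{-1/2})\qquad\text{as }L\to\infty.
\]
In particular, the energy of $u^0+v_L$ tends to $E$. By \eqref{RL1}, $u^0$
contributes $O(L^{-1})$ to the moment $R_L(0)$ of $u^0+v_L$. The contribution of
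$v_L$ is
\[
  \Lambda L^{-1/2}\iint W_1(r,z/L)\,g(r)g(z)\ \geq\ \tfrac12\Lambda L^{-1/2}
  =(4\sqrt E+1)L^{-1/2}
\]
for large $L$, because $W_1(r,0)\geq1-e^{-1}>\frac12$ for $r\geq1$. So
$u^0+v_L$ satisfies \eqref{crit} with $t_0=0$ and $L_0=L$, once $L$ is large.
\hfill$\Box$

\section{Flows without symmetry}
\label{generic}

Let $\cO\subset\cX$ be the set of data for which some horizontal translate of
the solution satisfies \eqref{crit}, for some $L_0$ and $t_0$. Lebesgue norms
are unaffected by translation, so the conclusions of
Proposition~\ref{criterion} hold for all data in $\cO$.

\subsection{Openness}

By \eqref{Rt},
\begin{equation} \label{Rint}
  R_L(t_0)=R_L(0)+\int_0^{t_0}B_L(u(t))\,dt,
\end{equation}
and by the trace theorem and \eqref{hessian}, $B_L$ is a bounded quadratic form
on $H^1(\R^3)$.

\begin{proposition} \label{open}
The set $\cO$ is open in $\cX$.
\end{proposition}

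\begin{proof}
Let $u^0\in\cO$ and $u^0_j\to u^0$ in $\cX$. After a translation, $u$ satisfies
\eqref{crit}. Apply Lemma~\ref{stability} with $U_j=u$. For large $j$, the
solution $u_j$ exists on $[0,t_0]$, and $u_j\to u$ in $C([0,t_0];H^3)$. The
initial moments converge by \eqref{RL1}, and so the moments $R_{L_0}(t_0)$
converge by \eqref{Rint}. The energies converge as well. Hence $u_j$ satisfies
the strict inequality \eqref{crit} for large $j$.
\end{proof}

\subsection{Adding a distant vortex ring}

\begin{proposition} \label{dense}
Let $u^0\in\cX$ have $T_{max}=\infty$, and let $v^0\in\Vax$ have total
circulation $\Gamma>0$. Then $u^0+v^0(\cdot-a)\in\cO$ for every horizontal
vector $a$ with $|a|$ sufficiently large.
\end{proposition}

\begin{proof}
Let $u$ and $v$ be the two global solutions, with energies $E_u$ and $E_v$. It
suffices to verify \eqref{crit} for the solution $u_a$ with the translated data
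$u^0(\cdot+a)+v^0$. Its energy is at most $\bar E=2(E_u+E_v)$, whatever $a$ is.
Using \eqref{arrive}, fix $L$ and $T=t_L$ so that
\begin{equation} \label{choice}
  R_L[v](T)>\frac\Gamma{16}>4\sqrt{\bar E/L},
\end{equation}
where square brackets indicate the solution whose moment is taken.

The field $U_a=u(\cdot+a)+v$ is bounded in $C([0,T];H^4)$, uniformly in $a$. It
solves the Euler equations with the force
\[
  f_a=(u(\cdot+a)\cdot\nabla)v+(v\cdot\nabla)u(\cdot+a).
\]
For each $t$, $f_a(t)\to0$ in $H^3$ as $|a|\to\infty$. To see this, approximate
$u(t)$ and $v(t)$ in $H^4$ by compactly supported fields, and use that $H^3$ is
an algebra. By dominated convergence, $f_a\to0$ in $L^1(0,T;H^3)$.
Lemma~\ref{stability} now shows that $u_a$ exists on $[0,T]$ for large $|a|$,
and that $u_a-U_a\to0$ in $C([0,T];H^3)$. In particular
$B_L(u_a)-B_L(U_a)\to0$, uniformly on $[0,T]$.

Since $w_L$ and $\nabla^2\Theta_L$ vanish at infinity, for each $t$ we have
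\[
  \int_{\p\HH}w_L|u(\cdot+a)|^2\,dx'
  +\int_{\HH}|\nabla^2\Theta_L|\,|u(\cdot+a)|^2\,dx\to0 .
\]
By the Cauchy--Schwarz inequality, $B_L(U_a(t))\to B_L(v(t))$, boundedly on
$[0,T]$. Likewise $R_L[u_a](0)\to R_L[v](0)$, because $A_L$ vanishes at infinity
and $\nabla\times u^0\in L^1$. Formula \eqref{Rint} therefore gives
\[
  R_L[u_a](T)\to R_L[v](T)\qquad\text{as }|a|\to\infty .
\]
By \eqref{choice}, $u_a$ satisfies \eqref{crit} for large $|a|$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}} \label{mainproof}

Let $\cO'=\cO\cap\cV$. By Proposition~\ref{open}, this set is open in $\cV$.
Define
\[
  \cG=\cO'\cup\big(\cV\setminus\overline{\cO'}\big),
\]
with the closure taken in $\cV$. This is the complement of the boundary of an
open set, so it is open and dense.

If $u^0\in\cO'$, then by Proposition~\ref{criterion} the solution either blows
up or stretches. It remains to show that all data outside $\overline{\cO'}$
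blow up. Suppose that $u^0\in\cV$ has $T_{max}=\infty$, and fix $v^0\in\Vax$
with positive total circulation. For each $\epsilon>0$, Proposition~\ref{dense}
provides $a$ such that
\[
  u^0+\epsilon v^0(\cdot-a)\in\cO',\qquad
  \|\epsilon v^0(\cdot-a)\|_{\cX}=\epsilon\|v^0\|_{\cX}.
\]
Hence $u^0\in\overline{\cO'}$, as required.

When $T_{max}<\infty$, the vorticity is unbounded by Theorem~\ref{exist}. This
proves the statements about $\cV$. The same argument, with $\cX$ and $\cO$ in
place of $\cV$ and $\cO'$, proves the statement about $\cX$.

Finally, we saw in Section~\ref{positive} that every $u^0\in\Vax$ with
$\Gamma>0$ belongs to $\cO'\subset\cG$. This is the remaining assertion of
Theorem~\ref{axthm}(a). \hfill$\Box$

\section{Appendix: a perturbation lemma}

\begin{lemma} \label{stability}
Let $T<\infty$. Let $U_j\in C([0,T];H^4)\cap C^1([0,T];H^3)$ be divergence-free
fields on $\R^3$, bounded in $C([0,T];H^4)$, which satisfy
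\[
  \p_tU_j+(U_j\cdot\nabla)U_j+\nabla p_j=f_j,\qquad
  f_j\to0\ \text{ in }L^1(0,T;H^3).
\]
Suppose that $u_j^0\in\cX$ and $u_j^0-U_j(0)\to0$ in $H^3$. Then for large $j$
the solution $u_j$ with data $u_j^0$ has $T_{max}>T$, and $u_j-U_j\to0$ in
$C([0,T];H^3)$.
\end{lemma}

\begin{proof}
The difference $e=u_j-U_j$ is divergence-free and, for some pressure
$\tilde p$, solves
\[
  \p_te+((U_j+e)\cdot\nabla)e+(e\cdot\nabla)U_j+\nabla\tilde p=-f_j .
\]
The usual $H^3$ energy estimate (see \cite[Chapter~3]{MB}) gives
\[
  \frac d{dt}\|e\|_{H^3}\leq C\big(\|U_j\|_{H^4}+\|e\|_{H^3}\big)\|e\|_{H^3}
  +\|f_j\|_{H^3}.
\]
Let $M$ bound $\|U_j(t)\|_{H^4}$. As long as $u_j$ exists and
$\|e\|_{H^3}\leq1$, Gr\"onwall's inequality yields
\[
  \|e(t)\|_{H^3}\leq\exp\big(C(M+1)T\big)
  \big(\|e(0)\|_{H^3}+\|f_j\|_{L^1(0,T;H^3)}\big).
\]
The right side tends to zero. So for large $j$ the bound holds on all of
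$[0,T]\cap[0,T_{max})$, by continuity. The vorticity of $u_j$ is then bounded
there, and $T_{max}>T$ by Theorem~\ref{exist}.
\end{proof}

\end{document}
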